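\documentclass[11pt]{amsart}
\usepackage{a4wide,amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lm}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\ve}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\ka}{\kappa}
\newcommand{\sm}{\sqrt\mu}
\newcommand{\cO}{\mathcal O}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cT}{\mathcal T}
\newcommand{\cH}{\mathcal H}
\newcommand{\cW}{\mathcal W}
\newcommand{\cK}{\mathcal K}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cU}{\mathcal U}
\newcommand{\Rey}{\mathrm{Re}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\db}[1]{[\![#1]\!]}
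\DeclareMathOperator{\dv}{div}
\DeclareMathOperator*{\esssup}{ess\,sup}

\begin{document}

\title[Darcy's law from the Boltzmann equation]{Darcy's law as a diffusion limit of the Boltzmann equation with thermostatted walls}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the nonlinear Boltzmann equation for hard spheres in a periodic porous medium whose walls reflect molecules diffusely at a fixed temperature. The pores have size $\ve$, the mean free path is $\ve/\la$ with $\la\ge1$, and the initial density is any smooth positive function. We prove that, when the pore Reynolds number $\ve\la^2$ is small, the solution is global and stays within $O(\ve\la^2)$ of a Maxwellian whose density solves a nonlinear diffusion equation with a pressure dependent permeability. If $\la\to\infty$ and $\ve\la^2\to0$, the limit is Darcy's law with the Stokes permeability, together with the porous medium equation.
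\end{abstract}

\maketitle

\section{Introduction}

We study a gas of hard spheres that fills the pores of a periodic solid. Let $\cO\subset\R^3$ be open and $\Z^3$-periodic, let $1/\ve$ be a positive integer, and put $\Omega_\ve=(\ve\cO)/\Z^3\subset\T^3$. The distribution $F_\ve(t,x,v)$ of the molecules obeys the Boltzmann equation
\begin{equation}\label{B}
\ve\la\,\partial_tF_\ve+v\cdot\nabla_xF_\ve=\frac\la\ve\,Q(F_\ve,F_\ve),\qquad t>0,\ x\in\Omega_\ve,\ v\in\R^3 .
\end{equation}
Here
\[
Q(F,G)(v)=\int_{\R^3\times\mathbb S^2}|(v-v_*)\cdot\omega|\,\big[F(v')G(v_*')-F(v)G(v_*)\big]\,dv_*d\omega,
\]
with $v'=v-((v-v_*)\cdot\omega)\omega$ and $v_*'=v+v_*-v'$. The parameter $\la\ge1$ is the ratio of the pore size to the mean free path, and it may depend on $\ve$. The factor $\ve\la$ selects the diffusive time scale.

The solid acts as a heat bath at unit temperature. With $\mu(v)=(2\pi)^{-3/2}e^{-|v|^2/2}$ and $n$ the outer normal,
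\begin{equation}\label{BC}
F_\ve(t,x,v)=\sqrt{2\pi}\,\mu(v)\int_{v_*\cdot n>0}F_\ve(t,x,v_*)\,v_*\cdot n\,dv_*,\qquad x\in\partial\Omega_\ve,\ v\cdot n<0 .
\end{equation}
At time zero the gas is at rest:
\begin{equation}\label{IC}
F_\ve(0,x,v)=\rho_0(x)\mu(v).
\end{equation}
The density $\rho_0$ is smooth and positive. It need not be close to a constant.

The pressure gradient drives a flow of speed $\ve\la$ through the pores, where the Knudsen number is $1/\la$. The Reynolds number of this flow is therefore
\[
\Rey:=\ve\la^2 .
\]
Our main result, Theorem \ref{main}, states that for small $\Rey$ one has $F_\ve=\rho_\la\mu+O(\Rey)$, uniformly in $t\ge0$ and $x$, where
\begin{equation}\label{lim}
\partial_t\rho_\la=\dv\big(\rho_\la\,\mathbb A(\la\rho_\la)\nabla\rho_\la\big),\qquad\rho_\la(0)=\rho_0 .
\end{equation}
The matrix $\mathbb A$ comes from a linearized Boltzmann problem in one cell. Its dependence on the pressure $\rho_\la$ is the effect observed by Klinkenberg \cite{Kl}. If $\la\to\infty$ and $\Rey\to0$, then \eqref{lim} turns into the porous medium equation and Darcy's law,
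\begin{equation}\label{PME}
\partial_t\rho+\dv(\rho u)=0,\qquad u=-\frac{\mathbb K}{\eta}\nabla\rho,\qquad\rho(0)=\rho_0 .
\end{equation}
Here $\eta$ is the viscosity of the hard sphere gas and $\mathbb K$ is the Stokes permeability divided by the porosity.

Thus only the mass survives as a macroscopic variable, since momentum and heat are handed to the walls within each pore. Smallness of $\Rey$ is the usual physical condition for Darcy's law. For viscous fluids, inertia changes the filtration law when $\Rey$ is of order one \cite{MM}. We do not treat that regime, nor walls of variable temperature.

Darcy's law was derived from the Stokes system in \cite{Ta,Al}. The porous medium equation was derived from the compressible Navier--Stokes equations in \cite{Ma}; see also \cite{FNT}. These works start from a continuum description with no slip at the walls. For a rarefied gas, equations like \eqref{lim} have been obtained by formal expansions, see e.g. \cite{CD,ADTY}. Rigorous diffusion limits are known when the molecules do not collide with each other \cite{Ba,BDG}.

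For the nonlinear Boltzmann equation, the results known to us concern a fixed domain and a gas near a constant state. Examples are the incompressible limit \cite{EGKM}, the steady states of \cite{Me}, and the decay at the rate of the heat equation between two plates \cite{CDZ}. We know of no earlier proof of \eqref{lim} or \eqref{PME} from \eqref{B}, even for fixed $\la$.

Our starting point is an idea of Basile, Komorowski and Olla \cite{BKO}, who treat a linear phonon equation with one thermostatted interface. The $L^2$ identity bounds the dissipation at the thermostat. After integration in time, the transport equation gives enough regularity to pass this information to the hydrodynamic field, and no boundary layer is needed. A related trace argument appears in \cite{MS}. We turn this idea into an inequality valid in each pore on each unit time interval, with a gain of integrability (Proposition \ref{obs}). Space-time inequalities of a similar kind appear in \cite{AAMN}, and the moment equations behind ours are those of \cite{G03}.

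We also use the $L^2$--$L^\infty$ method of \cite{G10}, its $L^6$ version and the control of a time derivative from \cite{EGKM}, and two-scale correctors \cite{BLP}. The solution is not smooth in $x$. In the spirit of periodic unfolding \cite{CDG}, we differentiate it with respect to translations of $\rho_0$, which commute with the wall condition.

\section{Preliminaries and the statement of the main result}

The constants $c,C>0$, and those implicit in $\lesssim$, depend only on $\cO$ and $\rho_0$ unless stated otherwise. They never depend on $\ve$, $\la$ or time.

\subsection{Assumptions about the medium}\label{geom}
We assume that $\cO\ne\R^3$ has Lipschitz boundary and that $\cY=\cO/\Z^3$ is connected. We fix $d\in\{1,2,3\}$ such that, for each $j\le d$, some path in $\cO$ joins a point $y$ to $y+e_j$. The function $\rho_0\in C^\infty(\T^3)$ is positive and depends only on $x_1,\dots,x_d$. A connected $\cO$ allows $d=3$. The cases $d=1$ and $d=2$ include pipes and gaps between plates.

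Mollifying the tangent measure of the $j$-th path gives a field
\begin{equation}\label{loop}
W^{(j)}\in C_c^\infty(\cY;\R^3),\qquad\dv W^{(j)}=0,\qquad\int_\cY W^{(j)}dy=e_j .
\end{equation}
Up to periodicity, $\partial\cO$ is covered by finitely many open coordinate cylinders $D$, with $D\cap\cO$ a Lipschitz domain. There is $t_0>0$ such that each $D$ has a ball $V$ of velocities with
\begin{equation}\label{cone}
v\cdot n(y)\ge c,\qquad y-tv\in\cO,\qquad\text{for }v\in V,\ 0<t\le t_0\text{ and a.e. }y\in D\cap\partial\cO .
\end{equation}

\subsection{Solutions of the kinetic equation}
Put $\tau=\ve^2\la$, $s=t/\tau$, $y=x/\ve$ and $\cT=\partial_s+v\cdot\nabla_y$. Then \eqref{B} reads
\begin{equation}\label{Bm}
\cT F=\la Q(F,F),\qquad y\in\cO .
\end{equation}
Let $w(v)=e^{|v|^2/8}$ and let $\nu(v)=\int|(v-v_*)\cdot\omega|\mu(v_*)dv_*d\omega$, which is comparable to $1+|v|$.

Our functions take values in a separable real Hilbert space $\cH$ with norm $|\cdot|$. For a time interval $I$, let $\cW$ be the class of $h:I\times\cO\times\R^3\to\cH$ such that $wh$ and $\nu^{-1}w\cT h$ are essentially bounded.

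The map $(y,v,t)\mapsto(y+tv,v)$ on $\partial\cO\times\R^3\times\R$ has Jacobian $|v\cdot n|$. By the area formula, almost every line crosses $\partial\cO$ transversally at a locally finite set of points, and it misses any given null set of $|v\cdot n|\,dS\,dv$. A function $h\in\cW$ is absolutely continuous along almost every line. Its one-sided limits define the traces on the walls and at fixed times. Green's formula, the chain rule and Duhamel's formula follow by integration along lines.

For $h=F/\sm$, condition \eqref{BC} becomes
\begin{equation}\label{bc}
h=\sm\,z(h)\quad\text{for }v\cdot n<0,\qquad z(h):=\sqrt{2\pi}\int_{v\cdot n>0}h\sm\;v\cdot n\,dv .
\end{equation}
Note that $z(\sm)=1$.

\begin{df}
A solution of \eqref{B}--\eqref{IC} is a function $F$ such that $F/\sm\in\cW$ on bounded time intervals, \eqref{Bm} holds a.e., and the traces satisfy \eqref{bc} and \eqref{IC}.
\end{df}

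\subsection{About the collision operator}
Write $\langle\cdot,\cdot\rangle$ for the pairing in $L^2(\R^3_v)$, and put
\[
\Gamma(f,h)=\frac{Q(\sm f,\sm h)+Q(\sm h,\sm f)}{2\sm},\qquad Lf=-2\Gamma(\sm,f)=\nu f-Kf .
\]
Let $P$ be the orthogonal projection onto $\ker L=\mathrm{span}\{1,v_j,|v|^2\}\sm$. Set
\[
f^\perp=f-Pf,\qquad f^\natural=f-\langle f,\sm\rangle\sm,\qquad|f|_\nu^2=\int\nu|f|^2dv,\qquad|f|_*^2=\int\nu^{-1}|f|^2dv .
\]
We use the following classical facts, see \cite{CIP} and \cite[Lemma 3]{G10}. The operator $L$ is symmetric, $P\Gamma=0$, and
\begin{gather}
\langle Lf,f\rangle\ge c|f^\perp|_\nu^2,\qquad|Lf|_*\lesssim|f^\perp|_\nu,\label{gap}\\
|\Gamma(f,h)|_*\lesssim|f|_\nu|h|_\nu,\qquad|\Gamma(f,h)|\lesssim\nu w^{-1}\,\sup_vw|f|\,\sup_vw|h| .\label{Gam}
\end{gather}
The bounds \eqref{Gam} hold for the gain and the loss terms separately. The gain and loss parts of $K$ are dominated by a positive integral operator $\cK$, whose kernel $k$ satisfies
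\begin{equation}\label{Grad}
\sup_v\int k(v,v_*)^2dv_*<\infty,\qquad\cK(w^{-1})\lesssim\frac{w^{-1}}{1+|v|}.
\end{equation}
Finally, let $A=(v\otimes v-\frac13|v|^2\mathrm{Id})\sm$ and $B=\frac12(|v|^2-5)v\sm$. Both are orthogonal to $\ker L$. The viscosity $\eta>0$ is defined by
\[
\langle A_{ij},L^{-1}A_{kl}\rangle=\eta\big(\delta_{ik}\delta_{jl}+\delta_{il}\delta_{jk}-\tfrac23\delta_{ij}\delta_{kl}\big).
\]

\subsection{About the permeability}
For $h$ defined on $\cY\times\R^3$ put $\Pi h=\sm\,|\cY|^{-1}\int_\cY\langle h,\sm\rangle dy$. For $\ka>0$ and $\xi\in\R^3$, consider the cell problem
\begin{equation}\label{cell}
(v\cdot\nabla_y+\ka L)\chi_\xi=\xi\cdot v\sm\quad\text{in }\cY\times\R^3,\qquad\Pi\chi_\xi=0,
\end{equation}
with the wall condition \eqref{bc}. Define matrices $\mathbb W$ and $\mathbb A$ by
\[
\mathbb W(\ka;y)\xi=\ka^{-1}\langle\chi_\xi,v\sm\rangle,\qquad\mathbb A(\ka)=|\cY|^{-1}\int_\cY\mathbb W(\ka;y)\,dy .
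\]
Let $W_\xi\in H^1_0(\cY;\R^3)$ be the divergence free field such that $\int\nabla W_\xi:\nabla W=\int\xi\cdot W$ for all divergence free $W\in H^1_0(\cY;\R^3)$. This is the Stokes cell problem, and $\mathbb K\xi:=|\cY|^{-1}\int_\cY W_\xi\,dy$.

\begin{prop}\label{perm}
Problem \eqref{cell} has a unique solution in $\cW$, and this solution is smooth in $\ka$. For $\ka\ge\ka_0>0$, $j\ge0$ and $\xi\in\R^d\times\{0\}$,
\[
|(\ka\partial_\ka)^j\mathbb A(\ka)|\le C_{j,\ka_0},\qquad\xi\cdot\mathbb A(\ka)\xi\ge c|\xi|^2 .
\]
Moreover, $\mathbb A(\ka)\to\mathbb K/\eta$ as $\ka\to\infty$.
\end{prop}

The proof is in Section \ref{seccell}. It follows that, on the range of $\rho_0$, the coefficient $r\mapsto r\mathbb A(\la r)$ is smooth and elliptic on $\R^d$, uniformly in $\la\ge1$. By the classical theory of quasilinear parabolic equations in divergence form \cite[Ch.~V]{LSU}, equation \eqref{lim} on $\T^d$ has a unique smooth global solution. It takes values in $[\min\rho_0,\max\rho_0]$, and each of its derivatives is bounded uniformly in $t$ and $\la$. The energy identity and Poincar\'e's inequality give exponential convergence to the mean in $L^2$. Interpolation then yields
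\begin{equation}\label{decay}
|\partial\rho_\la(t,x)|\lesssim e^{-ct}
\end{equation}
for each derivative $\partial$ in $(t,x)$ of positive order, with constants depending on that order. The same statements hold for \eqref{PME}.

\subsection{The formulation of the main result}
The scaled mass flux is $J_\ve=(\ve\la)^{-1}\int vF_\ve\,dv$.

\begin{thm}\label{main}
Under the assumptions of Section \ref{geom} there are $c_0,C,\delta_1>0$ with the following property. If $\la\ge1$ and $\Rey=\ve\la^2\le c_0$, then \eqref{B}--\eqref{IC} has a global solution $F_\ve\ge0$ such that
\begin{gather}
\sup_{t\ge0}\ \esssup_{\Omega_\ve\times\R^3}\ \frac{w}{\sm}\,\big|F_\ve-\rho_\la\mu\big|\le C\,\Rey,\label{m1}\\
\big\|J_\ve+\rho_\la\,\mathbb W(\la\rho_\la;x/\ve)\nabla\rho_\la\big\|_{L^2((0,\infty)\times\Omega_\ve)}\le C\,\Rey .\label{m2}
\end{gather}
It is the only solution for which the left side of \eqref{m1} is at most $\delta_1$.
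\end{thm}

\begin{cor}\label{darcy}
Extend $J_\ve$ by zero to $\T^3$ and let $\ve\to0$.
\begin{itemize}
\item[(1)] If $\la$ is fixed, then $F_\ve-\rho_\la\mu\to0$ in the norm of \eqref{m1}, and $J_\ve\rightharpoonup-|\cY|\rho_\la\mathbb A(\la\rho_\la)\nabla\rho_\la$.
\item[(2)] If $\la\to\infty$ and $\ve\la^2\to0$, then $F_\ve-\rho\mu\to0$ in the same norm, and $J_\ve\rightharpoonup-|\cY|\eta^{-1}\rho\,\mathbb K\nabla\rho$, where $\rho$ solves \eqref{PME}.
\end{itemize}
The weak limits hold in $L^2((0,\infty)\times\T^3)$.
\end{cor}

Both statements are proved in Section \ref{secproof}. Remark \ref{pert} covers perturbations of the initial datum \eqref{IC}.

\section{Some auxiliaries}

In this section $\ka\ge\ka_0>0$, and $\varrho$ is an operator on $\cH$, possibly depending continuously on $(s,y)$, such that
\begin{equation}\label{acc}
(\varrho f,f)_\cH\ge a|f|^2,\qquad|\varrho f|\le b|f| .
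\end{equation}
The constants may depend on $\ka_0,a,b>0$.

\subsection{Norms and the energy identity}
When the pointwise norms of $h$ are periodic in $y$, we write $\|h\|$ for the norm in $L^2(\cY\times\R^3)$ and set
\[
\|h\|_p=\big\||h|_\nu\big\|_{L^p(\cY)},\qquad\|h\|_*=\big\||h|_*\big\|_{L^2(\cY)},\qquad\|h\|_w=\esssup w|h| .
\]
The last norm does not require periodicity. Note that $\|h\|_2\lesssim\|h\|+\|h^\perp\|_2$. The dissipation at the walls is
\[
\cB(h)=\int_{\partial\cY}\int_{v\cdot n>0}|h-z(h)\sm|^2\,v\cdot n\,dv\,dS .
\]
If $h$ satisfies \eqref{bc}, then $\cB(h)=\int_{\partial\cY\times\R^3}|h|^2\,v\cdot n$. Also, $\varrho$ commutes with $L^{1/2}$. So if $\cT h+\ka\varrho Lh=g$, then \eqref{gap} and \eqref{acc} give
\begin{equation}\label{energy}
\frac12\frac d{ds}\|h\|^2+c\ka\|h^\perp\|_2^2+\frac12\cB(h)\le\int_{\cY\times\R^3}(g,h)_\cH .
\end{equation}

Let $D,V$ be as in \eqref{cone}, and let $0\le\zeta\in C_c^\infty(I\times D)$ with $I$ open. Green's formula for $\zeta|h|^2$ gives
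\begin{equation}\label{trace}
\int_{I\times\partial\cO\times V}\zeta|h|^2\le C_\zeta\int_{I\times(D\cap\cO)\times V}\big(|h|^2+|\cT h|^2\big).
\end{equation}
This holds whenever the right side is finite.

\subsection{Control of the hydrodynamic fields by the walls}
Fix a connected open set $\cU\subset\cO$ that is a finite union of bounded Lipschitz domains, projects onto $\cY$, and contains $D\cap\cO$ for one cylinder $D$. To obtain it, lift a finite cover of $\cY$ to one component of $\cO$ and join the pieces by chains of balls.

Let $I$ be an open interval of length one and put $\cC=I\times\cU$. For $h\in\cW$, let $\bar h\in\cH$ be the mean of $\langle h,\sm\rangle$ over $\cC$, and set
\[
\cE(h)^2=\int_\cC\big(|h^\perp|_\nu^2+|\cT h|_*^2\big)+\int_{I\times(D\cap\partial\cO)\times V}|h-z(h)\sm|^2 .
\]
When the norms are periodic, \eqref{cone} shows that
\begin{equation}\label{Eper}
\cE(h)^2\lesssim\int_I\big(\|h^\perp\|_2^2+\|\cT h\|_*^2+\cB(h)\big)ds .
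\end{equation}

\begin{prop}\label{obs}
For $h\in\cW$ there are functions $\Phi_1,\Phi_2\ge0$ on $\cC$ such that $|h-\bar h\sm|_\nu\le\Phi_1+\Phi_2$ and
\[
\|\Phi_1\|_{L^4(\cC)}+\|\Phi_1\|_{L^2(I;L^6(\cU))}\lesssim\cE(h),\qquad\|\Phi_2\|^2_{L^2(\cC)}\lesssim\int_\cC|h^\perp|_\nu^2 .
\]
\end{prop}

\begin{proof}
Subtracting $\bar h\sm$ does not change $\cE(h)$, so we assume $\bar h=0$. Write $Ph=(m_0+m\cdot v+m_4|v|^2)\sm$ and $\mathbf m=(m_0,m,m_4)$.

\emph{Step 1: moment equations.} The function $\mu^{-1/2}\cT Ph$ is a polynomial in $v$ with coefficients
\[
E_0=\partial_sm_0,\quad E_i=\partial_sm_i+\partial_im_0,\quad E_{ij}=\tfrac12(\partial_im_j+\partial_jm_i)+\delta_{ij}\partial_sm_4,\quad E_i'=\partial_im_4 .
\]
Pair the identity $\cT Ph=\cT h-\cT h^\perp$ with polynomials times $\sm$. This shows that each coefficient is a moment of $\cT h$ plus first derivatives of moments of $h^\perp$.

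Every third derivative of $\mathbf m$ is a linear combination of second derivatives of these coefficients. Indeed, with $S_{ij}=E_{ij}-\delta_{ij}\partial_sm_4$, we have $\partial_kS_{ij}=\partial_kE_{ij}-\delta_{ij}\partial_sE_k'$ and
\begin{align*}
\partial_j\partial_km_i&=\partial_jS_{ik}+\partial_kS_{ij}-\partial_iS_{jk},&\partial_s^2m_i&=\partial_sE_i-\partial_iE_0,\\
\partial_s^3m_4&=\partial_s^2E_{11}-\partial_1\partial_s^2m_1,&\partial_i\partial_j\partial_km_0&=\partial_j\partial_kE_i-\partial_s\partial_j\partial_km_i .
\end{align*}
Let $\nabla$ denote the gradient in $(s,y)$, and suppress constant coefficients. Then in $\cC$
\begin{equation}\label{third}
\nabla^3\mathbf m=\nabla^2\mathbf a+\nabla^3\mathbf b,\qquad|\mathbf a|\lesssim|\cT h|_*,\qquad|\mathbf b|\lesssim|h^\perp|_\nu .
\end{equation}

\emph{Step 2: a representation formula.} The set $\cC$ has a finite open cover $(\cC_i)$, with closed balls $\mathsf B_i\subset\R^4$ such that $p+tq\in\cC$ for $p\in\cC_i$, $q\in\mathsf B_i$ and $0\le t\le1$. Take $\vartheta\in C_c^\infty(\mathsf B_i)$ with integral one. Averaging Taylor's formula, as in \cite{DS}, we get on $\cC_i$
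\[
\mathbf m(p)=\sum_{j=0}^2\frac1{j!}\int\vartheta(q)\big((-q\cdot\nabla)^j\mathbf m\big)(p+q)\,dq-\frac12\int_0^1t^2\int\vartheta(q)\big((q\cdot\nabla)^3\mathbf m\big)(p+tq)\,dq\,dt .
\]
This holds in the sense of distributions, because locally it involves only a compact subset of $\cC$.

The first term is the convolution $\mathsf J\mathbf m$ with a smooth compactly supported kernel. The second term is $\mathsf R\nabla^3\mathbf m$, where $\mathsf R$ is a convolution with symbol of the form $\int_0^1t^2\sigma(t\xi)dt$, for a Schwartz function $\sigma$. This symbol is $O((1+|\xi|)^{-3})$. Extend $\mathbf m,\mathbf a,\mathbf b$ by zero. By \eqref{third} and Plancherel's theorem, on $\cC_i$
\begin{equation}\label{rep}
\mathbf m=\mathsf J\mathbf m+\mathbf m^{(1)}+\mathbf m^{(2)},\qquad\|\mathbf m^{(1)}\|_{H^1(\R^4)}\lesssim\|\mathbf a\|_{L^2},\qquad\|\mathbf m^{(2)}\|_{L^2(\R^4)}\lesssim\|\mathbf b\|_{L^2}.
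\end{equation}

\emph{Step 3: the walls.} We claim that $\|\mathbf m\|_{L^2(\cC)}\lesssim\cE(h)$. By expanding in an orthonormal basis we may take $\cH=\R$. If the claim fails, there are $h_n$ with $\bar h_n=0$, $\|\mathbf m_n\|_{L^2}=1$ and $\cE(h_n)\to0$.

The operator $\mathsf J$ is compact. So by \eqref{rep} a subsequence of $\mathbf m_n$ converges in $L^2(\cC)$ to some $\mathbf m$ of norm one. All the coefficients $E$ of this limit vanish. Hence $\mathbf m$ is a polynomial, and $h_\infty=(m_0+m\cdot v+m_4|v|^2)\sm$ satisfies $\cT h_\infty=0$.

By \eqref{trace}, the traces of $h_n$ converge to $h_\infty$ locally on $I\times(D\cap\partial\cO)\times V$. Therefore $h_\infty/\sm$ does not depend on $v$ there, that is, $m=0$ and $m_4=0$ on $I\times(D\cap\partial\cO)$. Since $E_i'=0$, we get $m_4\equiv0$. Then $m(s,\cdot)$ is an infinitesimal rigid motion that vanishes on a piece of surface, so $m\equiv0$. Finally $m_0$ is constant, and it has mean zero. This contradiction proves the claim.

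On $\cC_i$ we now take $\Phi_1=C|\mathsf J\mathbf m+\mathbf m^{(1)}|$ and $\Phi_2=C|\mathbf m^{(2)}|+|h^\perp|_\nu$. The bounds follow from the embedding of $H^1(\R^4)$ in $L^4(\R^4)\cap L^2(\R;L^6(\R^3))$.
\end{proof}

\subsection{Uniform bounds}
In the next lemma $I=[0,S]$ or $I=\R$, and $\|\cdot\|_w$ includes the supremum over $I$. When $I=\R$, the terms $U(0)$ and $G_1$ are omitted.

\begin{lm}\label{sup}
Let $U\in\cW$ be real and nonnegative, with $U\le\sm\,z(U)$ for $v\cdot n<0$. Let $G,G_1,G_2,C_1\ge0$ be constants.
\begin{itemize}
\item[(1)] If $\cT U+\ka\nu U\le(G_1+\ka\nu G_2)/w$, then $\|U\|_w\lesssim\|U(0)\|_w+SG_1+G_2$.
\item[(2)] If $\cT U+\ka\nu U\le C_1\ka\cK U+\ka\nu G/w$, then $\|U\|_w\lesssim\|U(0)\|_w+G+\Lambda$, with a constant depending also on $C_1$. Here
\[
\Lambda^2=\sup_{s,y}\ \ka^3\int_{\cO\cap\{|y'-y|<1/\ka\}}\int U(s,y',v)^2\,dv\,dy' .
\]
\item[(3)] If $\|g/\nu\|_w$ and $\|h(0)\|_w$ are finite, then $\cT h+\ka\varrho\nu h=g$ has a unique solution $h\in\cW$ satisfying \eqref{bc}.
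\end{itemize}
\end{lm}

\begin{proof}
Let $t_b(y,v)$ be the first positive time at which $y-tv$ meets $\partial\cO$, and let $Z=\esssup z(U)$. Duhamel's formula gives
\begin{equation}\label{duh}
U\le Z\sm\,e^{-\ka\nu t_b}+H .
\end{equation}
In case (1), $H=(\|U(0)\|_w+SG_1+G_2)/w$. In case (2), $H=(\|U(0)\|_w+G)/w+\Theta$, where
\[
\Theta(s,y,v)=C_1\ka\int_{0<t<t_b,\ s-t\in I}e^{-\ka\nu t}(\cK U)(s-t,y-tv,v)\,dt .
\]
By \eqref{cone}, $z(\sm e^{-\ka\nu t_b})\le1-c$. Applying $z$ to \eqref{duh}, we obtain
\begin{equation}\label{Z}
Z\lesssim\esssup z(H).
\end{equation}
This proves (1).

For (3), prescribe $z$ on the walls and integrate along lines. By \eqref{acc}, the propagator has norm at most $e^{-a\ka\nu t}$. The computation above shows that $z\mapsto z(h)$ is a contraction in $L^\infty$, and its fixed point is the solution.

We turn to (2). By \eqref{Grad}, $\|\Theta\|_w\lesssim\|\cK U\|_w\lesssim\|U\|_w$. We claim that for every $\delta>0$ and every $(s,y)$,
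\begin{equation}\label{avg}
\int\Theta\,dv\le\delta\|U\|_w+C_\delta\Lambda .
\end{equation}
For large $N$, the regions $|v|>N$, $\ka t<1/N$ and $\ka t>N$ contribute at most $\delta\|U\|_w$. In the remaining region we use $\cK U\lesssim\|U\|_{L^2_v}$, which follows from \eqref{Grad}, and substitute $y'=y-tv$. The Jacobian satisfies $t^{-3}\le N^3\ka^3$, and $|y'-y|\le N^2/\ka$. The Cauchy--Schwarz inequality then bounds this contribution by $C_N\Lambda$, which proves \eqref{avg}.

Since $z(\Theta)\lesssim\int\Theta\,dv$, \eqref{Z} gives $Z\lesssim\|U(0)\|_w+G+\delta\|U\|_w+C_\delta\Lambda$. We also have
\[
\|\cK\Theta\|_w\le\delta\|U\|_w+C_\delta\Lambda .
\]
For large $|v|$ this follows from the second bound in \eqref{Grad}. For bounded $|v|$ it follows from $(\cK\Theta)^2\lesssim\|\Theta\|_w\int\Theta\,dv$ and from \eqref{avg} with a smaller $\delta$.

Applying $\cK$ to \eqref{duh} now bounds $\|\cK U\|_w$, and hence $\|\Theta\|_w$, by a constant times $\|U(0)\|_w+G+\delta\|U\|_w+C_\delta\Lambda$. Insert this in \eqref{duh} and take $\delta$ small.
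\end{proof}

We apply the lemma to $U=|h|$, where $h\in\cW$ satisfies \eqref{bc} and $\cT h+\ka\varrho Lh=g$. In this case $U\le\sm z(U)$ for $v\cdot n<0$, and
\begin{equation}\label{kato}
\cT U+a\ka\nu U\le b\ka\cK U+|g| .
\end{equation}

\subsection{The cell problem}\label{seccell}
For functions on $\cY\times\R^3$ put
\[
\db h_\ka=\|h-\Pi h\|_4+\ka\|h^\perp\|_2+\ka^{-1/2}\|h-\Pi h\|_w,\qquad[g]_\ka=\|g^\perp\|_*+\ka\|Pg\|_*+\ka^{-3/2}\|g/\nu\|_w .
\]
By \eqref{gap} and \eqref{Grad},
\begin{equation}\label{Lh}
[\ka Lh]_\ka\lesssim\db h_\ka .
\end{equation}

\begin{prop}\label{stat}
Let $h\in\cW$ be independent of time and periodic in $y$. Suppose that it satisfies \eqref{bc} and $v\cdot\nabla_yh+\ka\varrho Lh=g$. Then
\[
\db h_\ka+(\ka\cB(h))^{1/2}\lesssim[g]_\ka .
\]
Let now $\cH=\R$ and $\varrho=1$. For every $g$ with $\|g/\nu\|_w<\infty$ and $\Pi g=0$ there is exactly one such $h$ with $\Pi h=0$. It depends smoothly on $(\ka,g)$.
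\end{prop}

\begin{proof}
We may assume $\Pi h=0$. Put $X^2=\ka^2\|h^\perp\|_2^2+\ka\cB(h)$. By \eqref{energy},
\[
X^2\lesssim[g]_\ka(X+\|h\|_2).
\]
The equation and \eqref{Eper} give $\cE(h)\lesssim X+[g]_\ka$. Since $\Pi h=0$, we have $|\bar h|\lesssim\|h-\bar h\sm\|_2$. So Proposition \ref{obs} yields $\|h\|_2\lesssim X+[g]_\ka$. Hence $X\lesssim[g]_\ka$.

Average the bound of Proposition \ref{obs} over time, and add $C|\bar h|$ to $\Phi_1$. This gives $|h|_\nu\le\Phi_1+\Phi_2$ on $\cY$, with
\[
\|\Phi_1\|_{L^6}+\ka\|\Phi_2\|_{L^2}\lesssim[g]_\ka .
\]
By H\"older's inequality, $\Lambda\lesssim\ka^{1/2}\|\Phi_1\|_{L^6}+\ka^{3/2}\|\Phi_2\|_{L^2}$. Lemma \ref{sup}(2) and \eqref{kato} then give $\|h\|_w\lesssim\ka^{1/2}[g]_\ka$. Finally, $|h|_\nu^4\lesssim\Phi_1^4+\|h\|_w^2\Phi_2^2$, so that $\|h\|_4\lesssim[g]_\ka$.

For existence, consider the operators
\[
\mathcal A_\theta=v\cdot\nabla_y+\ka(\nu-\theta K)+\theta\Pi,\qquad0\le\theta\le1 .
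\]
They map the Banach space of stationary periodic $h\in\cW$ satisfying \eqref{bc} into the space with norm $\|g/\nu\|_w$. By Lemma \ref{sup}(3), $\mathcal A_0$ is invertible.

Each $\mathcal A_\theta$ is bounded below. For $\theta<1$ this follows from $\langle(\nu-\theta K)h,h\rangle\ge(1-\theta)|h|_\nu^2$ and Lemma \ref{sup}(2). For $\theta=1$, the walls carry no mass flux, so $\Pi\mathcal A_1h=\Pi h$ and the estimate just proved applies. The lower bound is locally uniform in $\theta$, hence uniform on $[0,1]$. By the method of continuity, $\mathcal A_1$ is invertible. Its inverse is smooth in $\ka$, and it maps $\ker\Pi$ into $\ker\Pi$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{perm}]
Let $|\xi|=1$. Proposition \ref{stat} gives existence, smoothness and $\db{\chi_\xi}_\ka\lesssim\ka$. Differentiating \eqref{cell} and using \eqref{Lh}, we get $\db{(\ka\partial_\ka)^j\chi_\xi}_\ka\le C_j\ka$ by induction. This proves the upper bounds.

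Test \eqref{cell} with $W\cdot v\sm$, where $W\in C_c^\infty(\cY;\R^3)$, and extend the resulting identity to $W\in H^1_0$ by density. For divergence free $W$ it reads
\begin{equation}\label{test}
\int_\cY\xi\cdot W=-\int_\cY\langle\chi_\xi^\perp,A\rangle:\nabla W .
\end{equation}
For $\xi\in\R^d\times\{0\}$, the fields \eqref{loop} give $\|\chi_\xi^\perp\|_2\ge c$. By \eqref{energy}, $\xi\cdot\mathbb A\xi\ge c\|\chi_\xi^\perp\|_2^2$. This proves the lower bound.

Now let $\ka\to\infty$ and $h=\chi_\xi/\ka$. By Proposition \ref{stat}, $\cB(h)\to0$, and along a subsequence
\[
h\rightharpoonup h_0=\big(\alpha+u\cdot v+\tfrac12\theta(|v|^2-3)\big)\sm,\qquad\ka h^\perp\rightharpoonup h_1
\]
weakly for the norm $\|\cdot\|_2$. Also $v\cdot\nabla h\rightharpoonup-Lh_1$. Therefore
\[
-Lh_1=v\cdot\nabla h_0=\big(v\cdot\nabla(\alpha+\theta)+\tfrac13|v|^2\dv u\big)\sm+A:\nabla u+B\cdot\nabla\theta .
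\]
The first term on the right is the component in $\ker L$, so it vanishes. The other two terms are square integrable. By Korn's inequality, $\alpha,u,\theta\in H^1(\cY)$, and $\dv u=0$.

By \eqref{trace}, the trace on $(D\cap\partial\cO)\times V$ is locally weakly continuous. Since $\cB(h)\to0$, the function $h_0/\sm$ does not depend on $v$ there. This holds for every cylinder $D$, so $u\in H^1_0$.

Moreover $\langle h_1,A\rangle=\langle Lh_1,L^{-1}A\rangle=-\eta(\nabla u+\nabla u^T)$. Passing to the limit in \eqref{test}, we find $\eta u=W_\xi$. Hence $\mathbb A(\ka)\xi=|\cY|^{-1}\int\langle h,v\sm\rangle\,dy$ tends to $\mathbb K\xi/\eta$.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{secproof}

We write $\rho$ for $\rho_\la$ until the proof of Corollary \ref{darcy}, and we assume $\Rey\le1$.

\subsection{Correctors}
For each $(t,x)$, let $\varphi_1,\varphi_2$ be the periodic solutions of
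\begin{equation}\label{corr}
(v\cdot\nabla_y+\la\rho L)\varphi_1=-v\cdot\nabla\rho\,\sm,\qquad(v\cdot\nabla_y+\la\rho L)\varphi_2=-\la\partial_t\rho\,\sm-v\cdot\nabla_x\varphi_1
\end{equation}
that satisfy \eqref{bc} and $\Pi\varphi_i=0$. Then $\varphi_1=-\chi_{\nabla\rho}$ with $\ka=\la\rho$, so that
\begin{equation}\label{flux1}
\langle\varphi_1,v\sm\rangle=-\la\rho\,\mathbb W(\la\rho;y)\nabla\rho .
\end{equation}
The solvability condition for $\varphi_2$ is exactly \eqref{lim}.

\begin{lm}\label{corrb}
For each derivative $\partial$ in $(t,x)$, including the one of order zero,
\[
\db{\partial\varphi_1}_\la\lesssim\la e^{-ct},\qquad\db{\partial\varphi_2}_\la\lesssim\la^2e^{-ct}.
\]
\end{lm}

\begin{proof}
By \eqref{decay}, the first source in \eqref{corr} and its derivatives have norm $[\,\cdot\,]_\la\lesssim\la e^{-ct}$. Differentiating the equation adds terms $\la(\partial'\rho)L\partial''\varphi_1$, with $\partial''$ of lower order. These are controlled by \eqref{Lh}. Proposition \ref{stat} and induction give the first bound.

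The second source $g$ and its derivatives then satisfy $\|g\|_*\lesssim\la e^{-ct}$ and $\|g/\nu\|_w\lesssim\la^{3/2}e^{-ct}$. So $[g]_\la\lesssim\la^2e^{-ct}$, and the same induction applies.
\end{proof}

Put $\varphi=\varphi_1+\ve\varphi_2$. Since $\ve\la\le1$, it satisfies the same bounds as $\varphi_1$.

\subsection{Translations of the initial density}
Let $\mathcal P$ be the set of $\varrho\in C^2(\T^3)$ with $\varrho\ge\min\rho_0$ and $\|\varrho\|_{C^2}\le\sup_{t,\la}\|\rho_\la(t)\|_{C^2}$. It is convex and invariant under translations. From now on
\[
\cH=H^2(\T^3),\qquad|f|^2=\sum_{|\alpha|\le2}\beta^{2|\alpha|}\|\partial^\alpha f\|_{L^2}^2 .
\]
In this norm the commutators $[\partial^\alpha,\varrho]$ contribute $O(\beta)$. We fix $\beta>0$ so small that multiplication by any $\varrho\in\mathcal P$ satisfies \eqref{acc} with $a=\frac12\min\rho_0$. The space $\cH$ is an algebra, so \eqref{Gam} holds for $\cH$-valued functions. The translations $\mathsf S_\xi f=f(\cdot+\xi)$ are unitary and preserve products.

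Call an $\cH$-valued function on $\cO$ \emph{covariant} if $h(y+k)=\mathsf S_{\ve k}h(y)$ for all $k\in\Z^3$. Equivalently, $\hat h(y):=\mathsf S_{-\ve y}h(y)$ is periodic. The functions $h$ and $\hat h$ have the same pointwise norms, and these are periodic. We put
\[
\varrho(s,y)=\mathsf S_{\ve y}\,\rho(\tau s,\cdot).
\]
Likewise we identify $\varphi$ with the covariant function $\mathsf S_{\ve y}\varphi(\tau s,\cdot,y,v)$. By Minkowski's inequality, the bounds of Lemma \ref{corrb} also hold in the $\cH$-valued norms.

We look for a covariant solution $F=\varrho\mu+\sm\psi$ of \eqref{Bm}. This means that $\psi$ satisfies \eqref{bc} and
\begin{equation}\label{psi}
\cT\psi+\la\varrho L\psi=\la\Gamma(\psi,\psi)-\sm\,\cT\varrho,\qquad\psi(0)=0 .
\end{equation}
Evaluating $F$ at a point $x\in\T^3$ gives a real solution with initial density $\rho_0(x+\ve y)$. The solution $F_\ve$ is the one obtained at $x=0$. It is $\ve^{-1}\Z^3$-periodic in $y$, by covariance.

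Suppose that $F=\varrho\mu+\sm\psi$ and $F'=\varrho'\mu+\sm\psi'$ both solve \eqref{Bm}, where $\varrho$ and $\varrho'$ take values in $\mathcal P$. Then $h=(F'-F)/\sm$ satisfies
\begin{equation}\label{diff}
\cT h+\la\,\frac{\varrho+\varrho'}2\,Lh=2\la\,\Gamma\Big(\frac{\psi+\psi'}2,h\Big).
\end{equation}

\begin{lm}\label{local}
There are $\delta_1,\delta_2>0$ such that the following holds for small $\Rey$.
\begin{itemize}
\item[(1)] If $\psi(s_0)$ is covariant and $\|\psi(s_0)\|_w\le\delta_2$, then the equation in \eqref{psi} has a covariant solution on $[s_0,s_0+c/\la]$, with
\[
\|\psi(s)\|_w\le C\big(\|\psi(s_0)\|_w+\ve(s-s_0)\big)\le\delta_1 .
\]
\item[(2)] If $\|\psi\|_w,\|\psi'\|_w\le\delta_1$ on $[s_0,s]$ in \eqref{diff}, then $\|h(s)\|_w\le Ce^{C\la(s-s_0)}\|h(s_0)\|_w$. The same is true for real solutions.
\item[(3)] A real solution $F$ with $\|\psi\|_w\le\delta_1$ and $F(0)\ge0$ is nonnegative.
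\end{itemize}
\end{lm}

\begin{proof}
Write the equation as $\cT\psi+\la\varrho\nu\psi=\la\varrho K\psi+\la\Gamma(\psi,\psi)-\sm\cT\varrho$, and invert the left side by Lemma \ref{sup}(3). Lemma \ref{sup}(1) applies with $G_1=C(\la\|\psi\|_w+\ve)$ and $G_2=C\|\psi\|_w^2$. For a difference $h$ it applies with $G_1=C\la\|h\|_w$ and $G_2=C\delta_1\|h\|_w$. On an interval of length $c/\la$ we thus get a contraction in the ball of radius $\delta_1$, and the bound in (1). Iterating the estimate for differences gives (2).

For (3), let $F_-=\max(-F,0)$ and $U=F_-/\sm$, and let $Q^+$ be the gain term. For small $\delta_1$ the collision frequency of $F$ is at least $a\nu$. Also $-Q^+(F,F)\le Q^+(F_-,|F|)+Q^+(|F|,F_-)$. Hence
\[
\cT U+a\la\nu U\le C\la(1+\delta_1\nu)\,w^{-1}\|U\|_w,
\]
and $U\le\sm z(U)$ on the walls. Lemma \ref{sup}(1) gives $U=0$ on successive intervals of length $c/\la$.
\end{proof}

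Since $\psi(0)=0$, part (1) shows that
\begin{equation}\label{init}
\big\|(F(\sigma)-F(0))/\sm\big\|_w\lesssim\ve\sigma,\qquad0<\sigma\le c/\la .
\end{equation}
Apply part (2) with $F'=F(\cdot+\sigma)$. It follows that $\psi$ is locally Lipschitz in $s$ for the norm $\|\cdot\|_w$, as long as $\|\psi\|_w\le\delta_1$.

\subsection{Linear stability}
For a covariant function $\Psi$ put
\[
\tn\Psi=\la\|\Psi^\natural\|_4+\la^{1/2}\|\Psi^\natural\|_w+\|\Psi\|_w .
\]
The definitions give
\begin{equation}\label{comp}
\tn\Psi\lesssim\la\db{\hat\Psi}_\la+\|\Pi\hat\Psi\| .
\end{equation}

\begin{prop}\label{lin}
There is $\delta_0>0$ with the following property. Let $\tilde\varrho$ be continuous and covariant with values in $\mathcal P$. Let $\Psi$ be covariant and satisfy
\begin{equation}\label{hyp}
\sup_{0\le s\le S}\tn{\Psi(s)}\le\delta_0,\qquad\la\int_0^S\|\Psi^\perp\|_2^2\,ds\le M .
\end{equation}
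Suppose that a covariant $h\in\cW$ satisfies \eqref{bc} and
\[
\cT h+\la\tilde\varrho Lh=2\la\Gamma(\Psi,h)+g_1+g_2,\qquad Pg_1=0 .
\]
Then
\begin{equation}\label{lin1}
\sup_{s\le S}\|h\|^2+\int_0^S\big(\la\|h^\perp\|_2^2+\la^{-1}\|h^\natural\|_2^2\big)ds\le C_M\,\mathcal Z^2,
\end{equation}
where
\[
\mathcal Z^2=\|h(0)\|^2+\la^{-1}\int_0^S\big(\|g_1\|_*^2+\|g_2\|_*^2\big)ds+\Big(\int_0^S\|g_2\|_*\,ds\Big)^2 .
\]
If $g_1=g_2=0$, then also
\begin{equation}\label{lin2}
\sup_{s\le S}\|h\|_w\le C_M\la^{3/2}\|h(0)\|_w .
\end{equation}
The constant $C_M$ does not depend on $S$. The conclusions persist if $\delta_0$ is decreased.
\end{prop}

We postpone the proof to the last subsection and first deduce the theorem.

\subsection{Conclusion of the proof}
By Lemma \ref{corrb} and \eqref{comp}, $\tn{\ve\varphi}\lesssim\Rey$. Since $\ve^2\la\,ds=dt$, we also have $\la\int_0^\infty\|\ve\varphi^\perp\|_2^2\,ds\le M_0$ for some constant $M_0\ge1$. Fix $M=4M_0$ and take $\delta_0\le\delta_2$.

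Suppose that a solution $\psi$ of \eqref{psi} exists on $[0,S]$ and satisfies \eqref{hyp}. We show that, for small $\Rey$,
\begin{equation}\label{better}
\sup_{s\le S}\tn{\psi(s)}\le C\,\Rey,\qquad\la\int_0^S\|\psi^\perp\|_2^2\,ds\le M/2 .
\end{equation}

\emph{Step 1: comparison with the correctors.} Let $R=\psi-\ve\varphi$. By \eqref{corr} and \eqref{psi},
\[
\cT R+\la\varrho LR=2\la\Gamma\Big(\frac{\psi+\ve\varphi}2,R\Big)+g_1+g_2,
\]
where
\[
g_1=\tau\Gamma(\varphi,\varphi),\qquad g_2=-\ve^3(\la\partial_t\varphi+v\cdot\nabla_x\varphi_2).
\]
The coefficient $(\psi+\ve\varphi)/2$ satisfies \eqref{hyp} by convexity. Lemma \ref{corrb} and \eqref{Gam} give
\[
\|R(0)\|\lesssim\ve\la,\qquad\|g_1\|_*\lesssim\tau\la^2e^{-c\tau s},\qquad\|g_2\|_*\lesssim\ve^3\la^2e^{-c\tau s}.
\]
Therefore $\mathcal Z^2\lesssim\ve^2\la^2+\tau\la^3\lesssim\Rey^2$, and Proposition \ref{lin} yields
\begin{equation}\label{Rest}
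\sup_{s\le S}\|R\|^2+\int_0^S\big(\la\|R^\perp\|_2^2+\la^{-1}\|R^\natural\|_2^2\big)ds\lesssim\Rey^2 .
\end{equation}
This implies the second bound in \eqref{better}. Since $\Pi\hat\varphi=0$, it also gives $\|\Pi\hat\psi\|\lesssim\Rey$.

\emph{Step 2: slow derivatives.} Both $\mathsf S_\xi F$ and $F(\cdot+\sigma)$ are covariant solutions of \eqref{Bm}. Their differences with $F$ satisfy \eqref{diff}, with a coefficient that obeys \eqref{hyp}. In the norm $\|\cdot\|_w$, the initial values of these differences, divided by $\sm$, are $O(|\xi|)$ and, by \eqref{init}, $O(\ve\sigma)$.

Apply Proposition \ref{lin} and let $\xi,\sigma\to0$. The functions $h_x=\nabla_xF/\sm$ and $h_s=\partial_sF/\sm$ exist with values in $\cH$, and for a.e. $s\le S$
\begin{equation}\label{slow}
\ve\|h_x\|+\|h_s\|\lesssim\ve,\qquad\ve\|h_x\|_w+\|h_s\|_w\lesssim\ve\la^{3/2}.
\end{equation}
In particular $\|h_x\|_2^2\le\|h_x\|\,\|\nu h_x\|\lesssim\la^{3/2}$.

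\emph{Step 3: the cell estimate at a fixed time.} By Step 2, the periodic function $\hat F$ satisfies $(\partial_s+v\cdot\nabla_y+\ve v\cdot\nabla_x)\hat F=\la Q(\hat F,\hat F)$. So for a.e. $s$, the function $\hat\psi(s)$ belongs to $\cW$, satisfies \eqref{bc}, and solves
\[
v\cdot\nabla_y\hat\psi+\la\rho L\hat\psi=\la\Gamma(\hat\psi,\hat\psi)+g_0,\qquad g_0=-\hat h_s-\ve v\cdot\hat h_x .
\]
Step 2 gives $\|Pg_0\|_*\lesssim\ve$, $\|g_0\|_*\lesssim\ve\la^{3/4}$ and $\|g_0/\nu\|_w\lesssim\ve\la^{3/2}$. Hence $[g_0]_\la\lesssim\ve\la$.

Next, put $r=\langle\hat\psi,\sm\rangle$. Since $\Gamma(\sm,\sm)=0$,
\[
\Gamma(\hat\psi,\hat\psi)=-rL\hat\psi+\Gamma(\hat\psi^\natural,\hat\psi^\natural).
\]
By \eqref{hyp}, $|r|\lesssim\delta_0$, $\la\|\hat\psi^\natural\|_4\le\delta_0$ and $\|\hat\psi^\natural\|_w\le\delta_0$. Also $\hat\psi^\natural=(\hat\psi-\Pi\hat\psi)^\natural$. So \eqref{Gam} and \eqref{Lh} give
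\[
[\la\Gamma(\hat\psi,\hat\psi)]_\la\lesssim\delta_0\db{\hat\psi}_\la .
\]
If $\delta_0$ is small, Proposition \ref{stat} now yields $\db{\hat\psi}_\la\lesssim\ve\la$. By \eqref{comp} and Step 1, $\tn\psi\lesssim\Rey$ for a.e. $s$, and then for all $s\le S$ by continuity. This proves \eqref{better}.

\emph{Step 4: continuation.} Choose $c_0$ so small that the first bound in \eqref{better} is at most $\delta_0/2$. The left sides of \eqref{hyp}, with $\Psi=\psi$, are continuous in $S$ and vanish at $S=0$. By Lemma \ref{local}(1), the solution can be extended as long as \eqref{hyp} holds. Hence $\psi$ is global, and \eqref{better} and \eqref{Rest} hold with $S=\infty$.

Evaluation at $x=0$ is a bounded functional on $\cH$, so \eqref{m1} follows from \eqref{better}. Lemma \ref{local} gives uniqueness and positivity.

\emph{Step 5: the flux.} We have
\[
J_\ve=\la^{-1}\langle\varphi_1,v\sm\rangle+\ve\la^{-1}\langle\varphi_2,v\sm\rangle+(\ve\la)^{-1}\langle R^\natural,v\sm\rangle .
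\]
The first term is given by \eqref{flux1}. For a covariant function $G$, the square of its value at $0$ is at most $C|G|^2$, and $\int_{\Omega_\ve}|G(x/\ve)|^2dx=\int_\cY|G|^2dy$. So by Lemma \ref{corrb} the second term is $O(\ve\la)$ in $L^2((0,\infty)\times\Omega_\ve)$. By \eqref{Rest}, the squared norm of the third term is at most $C(\ve\la)^{-2}\tau\la\,\Rey^2=C\,\Rey^2$. This proves \eqref{m2}. \qed

\begin{proof}[Proof of Corollary \ref{darcy}]
Let $G(t,x,y)=\rho_\la\mathbb W(\la\rho_\la;y)\nabla\rho_\la$. By Lemma \ref{corrb} and Sobolev's embedding, $G$ is $O(e^{-ct})$ in $L^2(\cY;C^1(\T^3))$, uniformly in $\la$. Freezing $x$ in each cell, we see that
\[
1_{\Omega_\ve}G(t,x,x/\ve)-|\cY|\rho_\la\mathbb A(\la\rho_\la)\nabla\rho_\la\rightharpoonup0 .
\]
Together with Theorem \ref{main}, this gives (1).

For (2), note that $r\mathbb A(\la r)\to r\mathbb K/\eta$ uniformly on the range of $\rho_0$. By \eqref{decay}, the family $(\rho_\la)$ is relatively compact for uniform convergence of $(\rho_\la,\nabla\rho_\la)$ on $[0,\infty)\times\T^3$. Every limit is a smooth positive solution of \eqref{PME}, and this solution is unique.
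\end{proof}

\begin{rem}\label{pert}
Add to \eqref{IC} a term $\sm\,h_0(x,x/\ve,v)$, where $h_0$ is periodic in $y$ and
\[
\sigma:=\esssup_{y,v}\,w\|h_0(\cdot,y,v)\|_{H^2(\T^3)}\le c\la^{-5/2}.
\]
Then the new solution $F'$ is global and satisfies \eqref{m1} with right side $C(\Rey+\la^{3/2}\sigma)$. It is nonnegative if $F'(0)$ is.

Indeed, $h=(F'-F)/\sm$ solves \eqref{diff} with coefficient $\psi+h/2$. Suppose that \eqref{lin1} and \eqref{lin2} hold for $h$ on $[0,S]$. Lemma \ref{local} extends $F'$ to $[0,S+c/\la]$, with $\|h\|_w\lesssim\la^{3/2}\sigma$. Since $\tn h\lesssim\la\|h\|_w$, it follows from \eqref{better} that $\psi+h/2$ satisfies \eqref{hyp} on this longer interval. Proposition \ref{lin} restores the original constants, and the argument can be repeated.
\end{rem}

\subsection*{Proof of Proposition \ref{lin}}
Put $g=2\la\Gamma(\Psi,h)$ and $\cD=\la\|h^\perp\|_2^2+\cB(h)$. Since $Pg=Pg_1=0$, inequality \eqref{energy} gives
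\begin{equation}\label{en2}
\frac d{ds}\|h\|^2+c\cD\le C\la^{-1}\big(\|g\|_*^2+\|g_1\|_*^2+\|g_2\|_*^2\big)+C\|g_2\|_*\|h\| .
\end{equation}
We have to estimate $g$. Let $r=\langle\Psi,\sm\rangle$, so that $|r|\lesssim\delta_0$.

Consider first an interval $I=(j,j+1)\subset[0,S]$ with $j$ an integer, and apply Proposition \ref{obs} to $h$. On $\cC=I\times\cU$,
\[
2\Gamma(\Psi,h)=-rLh-\bar h\,L\Psi+2\Gamma(\Psi^\natural,h-\bar h\sm).
\]
Therefore
\[
|g|_*\lesssim\delta_0\la|h^\perp|_\nu+\la|\bar h|\,|\Psi^\perp|_\nu+\la|\Psi^\natural|_\nu\Phi_1+\delta_0\la\Phi_2 .
\]
By H\"older's inequality and \eqref{hyp}, the third term has $L^2(\cC)$ norm at most $C\delta_0\|\Phi_1\|_{L^4}\lesssim\delta_0\cE(h)$. Also $|\bar h|^2\lesssim\int_I\|h\|^2ds$. With $b_j=\la\int_I\|\Psi^\perp\|_2^2ds$, we obtain
\[
\int_I\|g\|_*^2\,ds\lesssim\delta_0^2\cE(h)^2+\delta_0^2\la\int_I\cD\,ds+\la b_j\int_I\|h\|^2ds .
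\]
On the other hand, the equation and \eqref{Eper} give
\begin{equation}\label{Eh}
\cE(h)^2\lesssim\int_I\big(\la\cD+\|g\|_*^2+\|g_1\|_*^2+\|g_2\|_*^2\big)ds .
\end{equation}
For small $\delta_0$, these two bounds combine into
\begin{equation}\label{win}
\la^{-1}\int_I\|g\|_*^2\,ds\lesssim\int_I\Big(\delta_0^2\cD+b_j\|h\|^2+\la^{-1}\big(\|g_1\|_*^2+\|g_2\|_*^2\big)\Big)ds .
\end{equation}

On an incomplete interval we use $g=-\la rLh+2\la\Gamma(\Psi^\natural,h)$ and $\la^{1/2}\|\Psi^\natural\|_w\le\delta_0$. This gives, at every time,
\begin{equation}\label{part}
\la^{-1}\|g\|_*^2\lesssim\delta_0^2\big(\cD+\|h\|^2\big).
\end{equation}

Let $Y(s)=\sup_{[0,s]}\|h\|^2$. Let $b(s)=b_j$ on the complete intervals and $b(s)=0$ elsewhere, so that $\int_0^Sb\,ds\le M$. Integrate \eqref{en2} over $[0,s]$, using \eqref{win} up to $\lfloor s\rfloor$ and \eqref{part} afterwards. Then take the supremum in time. For small $\delta_0$, the terms $\delta_0^2\int\cD$ and $\delta_0^2Y$ are absorbed on the left, and we get
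\[
Y(s)+\int_0^s\cD\,ds'\lesssim\mathcal Z^2+\int_0^sb(s')Y(s')\,ds' .
\]
By Gronwall's inequality, $Y(S)+\int_0^S\cD\,ds\le C_M\mathcal Z^2$.

On a complete interval, $h^\natural=(h-\bar h\sm)^\natural$, so Proposition \ref{obs} gives $\int_I\|h^\natural\|_2^2\,ds\lesssim\cE(h)^2$. Sum over $I$, using \eqref{Eh} and \eqref{win}. On the incomplete interval use $\|h^\natural\|_2^2\lesssim Y(S)+\cD$. This proves \eqref{lin1}.

Finally, let $g_1=g_2=0$. By \eqref{Gam}, $|g|\lesssim\delta_0\la\nu w^{-1}\|h\|_w$. Apply Lemma \ref{sup}(2) through \eqref{kato}, with $\Lambda\lesssim\la^{3/2}Y(S)^{1/2}$. We get
\[
\sup_{s\le S}\|h\|_w\lesssim\|h(0)\|_w+\delta_0\sup_{s\le S}\|h\|_w+\la^{3/2}Y(S)^{1/2}.
\]
Since $Y(S)\le C_M\|h(0)\|_w^2$, this gives \eqref{lin2} for small $\delta_0$. \qed

\end{document}
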